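\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\stgc}{s_{\mathrm{tgc}}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}

\begin{document}

\title{On parameter loci of H\'enon families of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real H\'enon maps $f_{P,b}:(x,y)\mapsto(P(x)-by,x)$, where $P$ has degree $d$ and $b\ne0$. For $d=2$, Arai and Ishii proved with computer assistance that the \textit{hyperbolic horseshoe locus} and the \textit{maximal entropy locus} are bounded by the same analytic graph. We determine both loci for every $d\geq3$ and every $b\neq0$.

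For fixed $b$, the maximal entropy locus is analytically diffeomorphic to the orthant $[0,\infty)^{d-1}$. Its interior is the hyperbolic horseshoe locus, and a map in an open face of codimension $k$ has exactly $k$ orbits of tangencies. When the zeros of $P$ are real and simple and are dilated about their mean, the boundary is crossed exactly once. In particular, every H\'enon map of maximal entropy is a limit of horseshoes. For these maps this answers a question of Bedford, Lyubich and Smillie.

The proof uses no computer. It rests on a trace identity, which shows that maximal entropy forces all solutions of certain finite boundary value problems to be real.
\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

\subsection{Preliminaries}

Fix an integer $d\geq2$ and a sign $\pm$. Let $\mathcal{P}\cong\R^{d-1}$ be the space of real polynomials $P(x)=\pm x^d+O(x^{d-2})$. The \textit{H\'enon family of degree $d$} is
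\[f_{P,b}\,:\,(x,y)\longmapsto(P(x)-by,\,x),\qquad (P,b)\in\mathcal{P}\times\R^{\times}.\]
Allowing an arbitrary real polynomial of degree $d$ gives nothing more, up to affine conjugacy and the choice of the sign.

Friedland and Milnor~\cite{FM} showed that the topological entropy satisfies $\htop(f_{P,b}|_{\R^2})\leq\log d$. Equality holds when $f_{P,b}$ is a \textit{hyperbolic horseshoe on $\R^2$}, that is, when its non-wandering set is hyperbolic and the dynamics on it is conjugate to the full shift on $d$ symbols. By an \textit{orbit of tangencies} we mean the orbit of a point where a stable and an unstable manifold of saddle periodic points are tangent.

\subsection{Main results}

Consider the \textit{hyperbolic horseshoe locus} and the \textit{maximal entropy locus}:
\begin{align*}
\mathcal{H}_{\R}&\equiv\bigl\{(P,b)\in\mathcal{P}\times\R^{\times}: f_{P,b}\mbox{ is a hyperbolic horseshoe on }\R^2\bigr\},\\
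\mathcal{M}_{\R}&\equiv\bigl\{(P,b)\in\mathcal{P}\times\R^{\times}: \htop(f_{P,b}|_{\R^2})=\log d\bigr\}.
\end{align*}
Bedford, Lyubich and Smillie~\cite[Section 10]{BLS} observed that the real polynomial automorphisms of maximal entropy form a closed set. They asked whether it contains anything besides limits of horseshoes.

Bedford and Smillie~\cite{BS1} proved in all degrees that a map of maximal entropy is hyperbolic or has a quadratic tangency. The description of the loci has been carried out for $P(x)=x^2-a$. There they are given by $a>a_{\mathrm{tgc}}(b)$ and $a\geq a_{\mathrm{tgc}}(b)$ for an analytic function $a_{\mathrm{tgc}}$. This is due to Bedford and Smillie~\cite{BS2} for small $|b|$ and to Arai and Ishii~\cite{AI} for all $b$. Arai, Ishii and Takahasi~\cite{AIT} then showed that $a_{\mathrm{tgc}}$ is monotone on each half-line. The proofs in~\cite{AI,AIT} use interval arithmetic on boxes designed for the quadratic family.

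We treat all the remaining degrees. For $s>0$ put $P_s(x)\equiv s^dP(x/s)$, so that the zeros of $P_s\in\mathcal{P}$ are those of $P$ multiplied by $s$.

\medskip

\noindent
\textbf{Main Theorem.}
{\itshape Let $d\geq3$. There exist real analytic functions $\Delta_1,\dots,\Delta_{d-1}$ on a neighborhood of $\mathcal{M}_{\R}$ so that
\[(\Delta_1,\dots,\Delta_{d-1},b)\,:\,\mathcal{M}_{\R}\longrightarrow[0,\infty)^{d-1}\times\R^{\times}\]
is a real analytic diffeomorphism of manifolds with corners, and the following hold.
\begin{enumerate}
\item A parameter in $\mathcal{M}_{\R}$ belongs to $\mathcal{H}_{\R}$ iff $\Delta_j>0$ for all $j$.
\item A map in $\mathcal{M}_{\R}$ has one orbit of tangencies for each $j$ with $\Delta_j=0$, and no others. This tangency is quadratic, occurs between invariant manifolds of points of period one or two, and has $\Delta_j$ as an unfolding parameter.
\item If $P$ has $d$ simple real zeros, there is $\stgc(P,b)\in(0,\infty)$ so that
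\[(P_s,b)\in\mathcal{H}_{\R}\iff s>\stgc(P,b),\qquad (P_s,b)\in\mathcal{M}_{\R}\iff s\geq\stgc(P,b).\]
Locally $\stgc$ is the maximum of at most $d-1$ real analytic functions. For any other $P$, no $(P_s,b)$ belongs to $\mathcal{M}_{\R}$.
\end{enumerate}}

\medskip

For $P(x)=x^2-1$ one has $P_s(x)=x^2-s^2$. Thus (iii) is the counterpart of the Main Theorem of~\cite{AI}. Together with that theorem, which we do not reprove, we obtain a statement for all degrees.

\medskip

\noindent
\textbf{Main Corollary.}
{\itshape For every $d\geq2$ we have $\overline{\mathcal{H}_{\R}}=\mathcal{M}_{\R}$ and $\partial\mathcal{H}_{\R}=\partial\mathcal{M}_{\R}$ in $\mathcal{P}\times\R^{\times}$. The intersections of either locus with $\{b>0\}$, with $\{b<0\}$ and with each slice $\{b=b_0\}$ are contractible.}

\medskip

The vertex of the orthant is a two-dimensional analogue of the Chebyshev polynomial. For each $b$ it is the only parameter of maximal entropy with $d-1$ orbits of tangencies. It depends analytically on $b$ and tends to $\pm2T_d(x/2)$ as $b\to0$, where $T_d(\cos\phi)=\cos d\phi$ (see Subsection~\ref{SUB:end}).

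\subsection{Open questions}

The question in~\cite{BLS} concerns all real polynomial automorphisms, hence also compositions of several H\'enon maps. We do not settle that case. Our proof of Theorem~\ref{THM:apriori} uses that the coefficients of the recurrence (\ref{rec}) below do not depend on $n$. It would be interesting to know whether the components of the maximal entropy locus are still orthants for compositions with prescribed degrees and Jacobians.

One may also ask for a version of our argument for $d=2$. The assumption $d\geq3$ enters in Lemma~\ref{LMM:trace} and in the constants of Lemma~\ref{LMM:cheb}.

\subsection{Outline of proof}

As in~\cite{BS2,AI}, we complexify the dynamics and single out the pieces of invariant manifolds whose intersections decide whether the entropy is maximal. The main difficulty is to control an \textit{arbitrary} map of maximal entropy, which is not known in advance to be connected to any horseshoe.

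In Section~\ref{SEC:truncation} we show that, for such a map, orbits with suitably frozen boundary values are real. The tool is Hermite's quadratic form. A one-variable relative of our trace identity is the theorem of Barnsley, Geronimo and Harrington~\cite{BGH} that the iterates of a centered polynomial are orthogonal with respect to its equilibrium measure.

In Section~\ref{SEC:complex} we deduce a lower bound for the critical values. We also construct four pieces of invariant manifolds, called the sides, by a contraction on sequences of the kind used near the anti-integrable limit~\cite{AA,SM}. In Section~\ref{SEC:real} we define $\Delta_j$ as the amount by which the $j$-th fold of an unstable side passes beyond a stable side, and prove that these functions are independent. Section~\ref{SEC:synthesis} combines this with~\cite{BS1}. Four lemmas in one variable are proved in Section~\ref{SEC:lemmas}.

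From now on $d\geq3$.

\section{Reality of Truncated Orbits}\label{SEC:truncation}

\subsection{Systems}

A \textit{system} $(p,\alpha,\beta)$ consists of a real polynomial $p$ of degree $d$ and non-zero real numbers $\alpha,\beta$ with
\[A+B=1,\qquad\mbox{where }A\equiv|\alpha|,\ B\equiv|\beta|.\]
The solutions of
\begin{equation}\label{rec}
p(x_n)=\alpha x_{n+1}+\beta x_{n-1}
\end{equation}
correspond to the orbits of the H\'enon map $f:(x_n,x_{n-1})\mapsto(x_{n+1},x_n)$. The map $f_{P,b}$ is given by the system $(P,1,b)/(1+|b|)$. Let $K\subset\C^2$ be the set of points with bounded orbit. We call a system \textit{maximal} if $\htop(f|_{\R^2})=\log d$. We rely on the following known results.

\begin{thm}[{\cite[Theorem 10.1]{BLS}, \cite[Theorems 1 and 2]{BS1}}]\label{THM:known}
A system is maximal iff all complex periodic points are real, and iff $K\subset\R^2$. In this case $K$ is the closure of the set of periodic points, all periodic points are saddles, and $f^n$ has $d^n$ distinct fixed points. Moreover, either $K$ is a hyperbolic set or $f$ has an orbit of tangencies.
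\end{thm}

In particular $\mathcal{M}_{\R}$ is closed. Maximality is preserved by time reversal, which exchanges $\alpha$ and $\beta$. It is also preserved by an \textit{affine change} $x=\lambda x'+\mu$ with $\lambda>0$, which keeps $\alpha,\beta$ and replaces $p$ by
\[\bigl(p(\lambda x'+\mu)-(\alpha+\beta)\mu\bigr)/\lambda.\]
The mean $\zeta$ of the zeros of $p$ transforms as a point under affine changes.

\subsection{Truncation}

\begin{thm}[\textbf{Truncation}]\label{THM:truncation}
Every maximal system has the following properties.
\begin{enumerate}
\item Let $N\geq1$. Every complex solution of (\ref{rec}) for $1\leq n\leq N$ with $x_0=x_{N+1}=\zeta$ is real.
\item Every bounded complex solution of (\ref{rec}) for $n\geq1$ with $x_0=\zeta$ is real.
\item If $\zeta=0$, then $p$ has $d$ simple real zeros.
\end{enumerate}
\end{thm}

To prove this we may assume $\zeta=0$. Write $\sum_{\mathrm{tr}}$ for the sum over the $d^N$ solutions of the truncated problem in (i). Write $\sum_{\mathrm{per}}$ for the sum over the $d^{N+2}$ solutions of (\ref{rec}) indexed by $n\in\Z/(N+2)\Z$. Both are counted with multiplicity.

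\begin{lmm}\label{LMM:trace}
If $\Phi(x_1,\dots,x_N)$ is a polynomial of degree at most $2d-2$ in each variable, then $\sum_{\mathrm{per}}\Phi=d^2\sum_{\mathrm{tr}}\Phi$.
\end{lmm}

\begin{proof}
We may take $\Phi=\prod x_n^{k_n}$ with $k_n\leq2d-2$ and $k_0=k_{N+1}=0$. Consider the equations $p(x_n)=\alpha_nx_{n+1}+\beta_nx_{n-1}$ for $n\in\Z/(N+2)\Z$, with independent coefficients $\alpha_n,\beta_n$. Their leading monomials $x_n^d$ are pairwise coprime. Hence the monomials of degree less than $d$ in each variable form a basis of the quotient algebra. The sum of $\Phi$ over the solutions is the trace of multiplication by $\Phi$ on this algebra.

The trace is computed by repeatedly replacing $x_n^d$ by a linear combination of $\alpha_nx_{n+1}$, $\beta_nx_{n-1}$ and powers $x_n^l$. Here $l\leq d-2$ because $\zeta=0$. Suppose that $\prod\alpha_n^{i_n}\beta_n^{j_n}$ occurs in the trace. Then some sequence of replacements leads from $\Phi$ times a basis monomial back to that monomial. Counting the exponent of $x_n$ gives
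\begin{equation}\label{balance}
m_n\equiv k_n+i_{n-1}+j_{n+1}-d(i_n+j_n)\in\{0,2,3,4,\dots\}.
\end{equation}

Put $E_n\equiv di_n-j_{n+1}$ and $E'_n\equiv dj_{n+1}-i_n$. The inequalities $m_n\geq0$ imply
\[E_n\leq k_n+E_{n-1}/d,\qquad E'_n\leq k_{n+1}+E'_{n+1}/d.\]
Taking maxima shows $E_n,E'_n\leq2d$ for all $n$. Hence $E_0\leq2$, and by induction $E_N<2d$. Likewise $E'_{N+1}\leq2$ and $E'_N\leq2/d<1$, so $dj_{N+1}\leq i_N$. It follows that $(d^2-1)j_{N+1}\leq E_N<2d$. Since $d\geq3$, we get $j_{N+1}=0$ and then $i_N\leq1$. By symmetry $i_0=0$ and $j_1\leq1$.

Now (\ref{balance}) gives $di_{N+1}\leq1+j_0$ and $dj_0\leq1+i_{N+1}$, so $i_{N+1}=j_0=0$. Thus $m_{N+1}=i_N$ and $m_0=j_1$. The value $1$ is excluded in (\ref{balance}), so $i_N=j_1=0$.

The trace is therefore independent of $\alpha_N,\alpha_{N+1},\alpha_0,\beta_{N+1},\beta_0,\beta_1$. When these six coefficients vanish, the equations split into the truncated problem and $p(x_0)=p(x_{N+1})=0$.
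\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:truncation}]
(i) Suppose that there is a non-real solution. Choose a real polynomial $F$ equal to $\pm\sqrt{-1}$ at this solution and its conjugate, and to $0$ at the other solutions. After reduction modulo the truncated equations, $F$ has degree less than $d$ in each variable. Then $\sum_{\mathrm{tr}}F^2<0\leq\sum_{\mathrm{per}}F^2$, contrary to Lemma~\ref{LMM:trace}.

(ii) Write $x_{N+1}=Q_N(x_1)$ for the solution with $x_0=0$. The $d^N$ zeros of $Q_N$ are real by (i). They are bounded uniformly in $N$, because a coordinate $x_n$ of maximal modulus in a truncated solution satisfies $|p(x_n)|\leq|x_n|$.

Suppose that $Q_N(x)$ is bounded in $N$ for some $x\notin\R$. Let $x'$ have the same real part as $x$ and half its imaginary part. Comparing linear factors gives $|Q_N(x')|\leq\kappa^{d^N}|Q_N(x)|$ for some $\kappa<1$. So the orbit of $(x',0)\neq(0,0)$ tends to the origin faster than any exponential. This is impossible, since the origin is then fixed and $f^{-1}$ is Lipschitz near it.

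(iii) The zeros are real by (i) for $N=1$. If they are not distinct, some real $F\neq0$ of degree less than $d$ vanishes on them. By Lemma~\ref{LMM:trace}, $F(x_1)$ vanishes on all solutions indexed by $\Z/3\Z$. These include $d$ distinct constant solutions, a contradiction.
\end{proof}

\subsection{Lemmas in one variable}

Suppose that $p$ has $d-1$ simple real critical points. For a sign $\nu\in\{+,-\}$ we use the following notation.

\medskip
\begin{tabular}{ll}
$e_\nu$ & the sign of $p$ near $\nu\infty$\\
$q_\nu$ & the polynomial $y\mapsto e_\nu p(\nu y)$\\
$c_\nu$ & the largest critical point of $q_\nu$\\
$\psi_\nu$ & the inverse of $q_\nu|_{[c_\nu,\infty)}$, which is increasing and concave\\
$C$, $L$ & the interval $[-c_-,c_+]$ and its length\\
$W(p)$ & the interval of all $w\in\R$ so that $p-w$ has only real zeros\\
$D(u,v)$ & the open disk in $\C$ with diameter $(u,v)\subset\R$\\
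$\HH$ & the upper half-plane
\end{tabular}
\medskip

\noindent
If $p$ has simple real zeros $z_1<\dots<z_d$, then $e_j$ denotes the sign of $p$ on $(z_j,z_{j+1})$ and $w_j$ the maximum of $|p|$ there. In this case a compact interval $V$ lies in $W(p)$ iff $w_j\geq\max e_jV$ for all $1\leq j\leq d-1$.

Let $T(x)\equiv4x^3-3x$, and let $\tau:[-1,\infty)\to[1/2,\infty)$ be its increasing concave inverse. We will use
\begin{equation}\label{tau}
\tau(1)=1,\qquad\tau'(1)=\frac19,\qquad\tau\Bigl(-\frac23\Bigr)>\frac7{10},\qquad 1-v=(1-\tau(v))(1+2\tau(v))^2.
\end{equation}

Since the critical values are real, $\psi_\nu$ extends holomorphically to $\C\setminus(-\infty,q_\nu(c_\nu)]$. Its restriction to either open half-plane extends continuously to the real line.

\begin{lmm}\label{LMM:branch}
We have $\Re\psi_\nu\geq c_\nu$. If $q_\nu(c_\nu)<u<v$, then $\psi_\nu(D(u,v))\subset D(\psi_\nu(u),\psi_\nu(v))$.
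\end{lmm}

\begin{lmm}\label{LMM:cheb}
{\rm(i)} The set $p^{-1}(W(p))$ lies within distance $L/2$ of $C$.

{\rm(ii)} Let $V\subset W(p)$ be a compact interval of length $2\omega>0$, and let $m_\nu$ be the midpoint of $e_\nu V$. If $p^{-1}(V)$ lies in an interval of length $2\ell$, then
\[\psi_\nu'(u)\leq\frac3d\cdot\frac{\ell}{\omega}\,\tau'\Bigl(\frac{u-m_\nu}{\omega}\Bigr)\qquad\mbox{for all }u>m_\nu-\omega.\]
\end{lmm}

\begin{lmm}\label{LMM:zero}
Let $p$ have $d$ simple zeros in $(-M,M)$. Let $G$ be continuous on $\{|t|\leq M,\ \Im t\geq0\}$ and holomorphic in the interior, with $\Re G>0$ and $\max|G|<\min_{|t|=M}|p(t)|$. If $e_jp-G$ has no zero in the interior, then $e_jp(t)\geq\Re G(t)$ for some $t\in(z_j,z_{j+1})$.
\end{lmm}

\begin{lmm}\label{LMM:numerical}
Let $A,B>0$ with $A+B=1$, and let $B/2\leq\delta\leq\min\{B,1/2\}$. Put $\omega\equiv1-2A\delta$ and $u\equiv A(1-\delta)-B$. Then $u>-\omega$ and $\tau(1/\omega)-\tau(u/\omega)<\delta$.
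\end{lmm}

The proofs are given in Section~\ref{SEC:lemmas}.

\section{Dynamics and Parameter Space over $\C$}\label{SEC:complex}

\subsection{Sides}

\begin{dfn}
We call $p$ \textit{normalized} if it has $d$ simple zeros in $(-1,1)$ and $|p(1)|=|p(-1)|=1$.
\end{dfn}

A normalized polynomial satisfies $\psi_\nu(1)=1$ and
\begin{equation}\label{modulus}
|p(x)|>|x|\ \mbox{ for }|x|>1,\qquad |p'(x)|\geq d/2\ \mbox{ for }|x|=1.
\end{equation}
Indeed, $\log|p(e^{i\phi})|$ is a concave function of $\cos\phi$, so $|p|\geq1$ on the unit circle. Moreover $\Re(xp'/p)=\sum_i\Re\frac{x}{x-z_i}\geq d/2$ for $|x|\geq1$.

Put $\nu^*\equiv e_\nu\sgn\alpha$. Given $\nu$, define $\nu_1\equiv\nu$ and $\nu_{n+1}\equiv\nu_n^*$.

\begin{prp}\label{PRP:sides}
Let $p$ be normalized. Suppose that $r_\pm\in(0,1)$ satisfy
\begin{equation}\label{trap}
u_\nu\equiv Ar_{\nu^*}-B>q_\nu(c_\nu)\quad\mbox{and}\quad\psi_\nu(u_\nu)>r_\nu\qquad(\nu=\pm).
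\end{equation}
Let $M>1$ be close to $1$. For each $\nu$ and $|t|<M$, there is a unique solution of (\ref{rec}) for $n\geq1$ with $x_0=t$ and $y_n\equiv\nu_nx_n\in D(r_{\nu_n},M)$. It is holomorphic in $t$, is real for real $t$, and continues analytically to all nearby systems. For $|t|\leq1$ we have $y_n\in\overline{D(\psi_{\nu_n}(u_{\nu_n}),1)}$.
\end{prp}

\begin{proof}
The recurrence reads $q_{\nu_n}(y_n)=Ay_{n+1}+e_{\nu_n}\beta x_{n-1}$. We solve it on the branches $\psi_{\nu_n}$, and uniqueness is understood in this sense. Thus we seek a fixed point of
\[(y_n)_{n\geq1}\longmapsto\bigl(\psi_{\nu_n}(Ay_{n+1}+e_{\nu_n}\beta x_{n-1})\bigr)_{n\geq1}\]
in $\prod_nD(r_{\nu_n},M)$. The argument of $\psi_{\nu_n}$ lies in $D(Ar_{\nu_{n+1}}-BM,M)$, and $\psi_\pm(M)<M$. By (\ref{trap}) and Lemma~\ref{LMM:branch}, each coordinate of the image lies in a fixed compact subset of the corresponding disk.

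The map is therefore a uniform contraction for the supremum of the Poincar\'e metrics. This persists under small complex perturbations of the system. For $|t|\leq1$ the map preserves the product of the closed disks in the statement.
\end{proof}

\begin{dfn}
We write $Y^s_\nu(t)\equiv y_1$ and call the curves $x_1=\nu Y^s_\nu(x_0)$ the \textit{stable sides}. The \textit{unstable sides} $x_{-1}=\nu Y^u_\nu(x_0)$, and the corresponding $\nu_n$ and $y_n$ for $n\leq-1$, are defined by exchanging $\alpha$ and $\beta$.
\end{dfn}

After decreasing $M$, the sides are holomorphic near $\{|t|\leq M\}$, with positive real part and modulus at most $M$ there. Uniqueness gives $y_{n+1}=Y^s_{\nu_{n+1}}(x_n)$, so
\begin{equation}\label{functional}
q_\nu(Y^s_\nu(t))=AY^s_{\nu^*}(\nu Y^s_\nu(t))+e_\nu\beta t.
\end{equation}
The sequence $(\nu_n)_{n\geq2}$ has period one or two, and the maps $\nu Y^s_\nu$ send $\{|t|<M\}$ into a compact subset of itself. Hence all points of a stable side converge to a single cycle of period one or two. The same holds backward in time for an unstable side.

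\subsection{A priori bound}

\begin{thm}[\textbf{A Priori Bound}]\label{THM:apriori}
After an affine change, every maximal system has a normalized polynomial with $w_j>1-AB$ for all $j$.
\end{thm}

\begin{proof}
By time reversal we may assume $B\leq1/2\leq A$. We apply Lemma~\ref{LMM:zero} three times: to orbits of length three, to half-infinite orbits, and to full orbits. Given $j$, write $\mu\equiv e_j\sgn\alpha$ and $\mu'\equiv e_j\sgn\beta$. For $x_0=t$, $x_1=\mu y_1$ and $x_{-1}=\mu'y_{-1}$, the recurrence at $n=0$ reads
\begin{equation}\label{center}
e_jp(t)=Ay_1+By_{-1}.
\end{equation}

\smallskip
\noindent\textit{Step 1: orbits of length three.}
Translate so that $\zeta=0$. By Theorem~\ref{THM:truncation} (iii), $p$ has simple real zeros. Its critical points have mean zero, so $c_\pm>0$. Put
\[G(t)\equiv A\psi_\mu(e_\mu\beta t)+B\psi_{\mu'}(e_{\mu'}\alpha t).\]
A zero of $e_jp-G$ gives a solution of (\ref{rec}) for $|n|\leq1$ with $x_{\pm2}=0$. By Theorem~\ref{THM:truncation} (i) there is none in $\HH$. Since $G=O(|t|^{1/d})$, Lemma~\ref{LMM:zero} applies for large $M$. With Lemma~\ref{LMM:branch} it gives $w_j\geq Ac_\mu+Bc_{\mu'}$. This means
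\[V\equiv\alpha C+\beta C\subset W(p),\]
a relation invariant under affine changes. The length of $V$ is $L$. By Lemma~\ref{LMM:cheb} with $\ell=L$ and $\omega=L/2$,
\begin{equation}\label{first}
\psi_\nu'(u)\leq2\tau'\Bigl(1+\frac{2(u-\max e_\nu V)}{L}\Bigr)\qquad\mbox{for }u>\min e_\nu V.
\end{equation}

\smallskip
\noindent\textit{Step 2: normalization.}
We seek an interval $J=[-M_-,M_+]$ with $c_\nu\leq M_\nu\leq c_\nu+\frac23L$ and
\begin{equation}\label{normal}
M_\nu=\psi_\nu\bigl(\max e_\nu(\alpha J+\beta J)\bigr)\qquad(\nu=\pm).
\end{equation}
For such $J$, the argument of $\psi_\nu$ exceeds $\max e_\nu V$ by an amount in $[0,\frac23L]$. By Lemma~\ref{LMM:cheb} (i) and (\ref{first}), the right-hand side lies between $c_\nu$ and $c_\nu+\frac12L+\frac29\cdot\frac23L<c_\nu+\frac23L$. Brouwer's theorem gives a solution.

Make an affine change so that $J=[-1,1]$. Then $\psi_\nu(1)=1$ and
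\begin{equation}\label{excess}
0<1-c_\nu\leq\tfrac23L.
\end{equation}
Since $L=c_++c_-$, this implies $L\geq6/7$ and $c_\nu\geq1/5$. So $0$ is interior to $V$, and $p$ is normalized.

\smallskip
\noindent\textit{Step 3: the stable sides.}
Take $r_\nu=c_\nu$ in (\ref{trap}), so that $u_\nu=\max e_\nu\alpha C-B$. By (\ref{excess}),
\[u_\nu-\min e_\nu V\geq AL-\tfrac23BL=(1-\tfrac53B)L>0.\]
Hence the stable sides exist. Put $\delta^s\equiv\max_\nu\max_{[-1,1]}(1-Y^s_\nu)$.

Let $\kappa_\nu$ be the slope of the chord of $\psi_\nu$ over $[\max e_\nu V-\frac53BL,\ \max e_\nu V]$. Concavity of $\tau$ and (\ref{tau}) give $\tau(1-\frac{10}3B)\geq1-\frac35B$. So (\ref{first}) and (\ref{tau}) yield
\[1/\kappa_\nu\geq\tfrac12(3-\tfrac65B)^2\geq\tfrac92-\tfrac{18}5B.\]
For $t\in[-1,1]$, the number $U=q_\nu(Y^s_\nu(t))$ satisfies $U\geq u_\nu$ and $1-U\leq A\delta^s+2B$ by (\ref{functional}). Concavity of $\psi_\nu$ gives $1-\psi_\nu(U)\leq\kappa_\nu(1-U)$. Therefore $(\frac9{10}+\frac{13}5A)\delta^s\leq2B$. As $1/2\leq A\leq1$, we conclude
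\begin{equation}\label{deltas}
\delta^s\leq B,\qquad A\delta^s\leq\tfrac47B\leq\tfrac23BL.
\end{equation}

\smallskip
\noindent\textit{Step 4: half-infinite orbits and the unstable sides.}
Put
\[G(t)\equiv AY^s_\mu(t)+B\psi_{\mu'}\bigl(e_{\mu'}(\alpha t+\beta\zeta)\bigr).\]
A zero of $e_jp-G$ gives a bounded solution of (\ref{rec}) for $n\geq-1$ with $x_{-2}=\zeta$. It is real by Theorem~\ref{THM:truncation} (ii). For $M>1$ close to $1$ we have $\Re G>0$ and, by (\ref{modulus}), $|G|\leq M$ on the half-disk. So Lemma~\ref{LMM:zero} gives
\[V'\equiv\alpha R+\beta C\subset W(p),\qquad\mbox{where }R\equiv\Bigl[-\min_{[-1,1]}Y^s_-,\ \min_{[-1,1]}Y^s_+\Bigr]\supset C.\]
The length $2\omega'$ of $V'$ is at least $L$, and $p^{-1}(V')\subset[-1,1]$. Put $u'_\nu\equiv\max e_\nu\beta C-A$. By (\ref{excess}) and (\ref{deltas}),
\[u'_\nu-\min e_\nu V'\geq BL-A\delta^s\geq\tfrac13BL,\qquad 1-\max e_\nu V'\leq A\delta^s+\tfrac23BL\leq\tfrac43BL.\]
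The first inequality gives (\ref{trap}) for the reversed system with $r_\nu=c_\nu$. Hence the unstable sides exist. Define $\delta^u$ in the same way as $\delta^s$.

Let $\xi\equiv BL/(3\omega')\leq1/3$. By Lemma~\ref{LMM:cheb} (ii) with $\ell=1$, concavity of $\tau$ and (\ref{tau}),
\[1-\psi_\nu(u'_\nu)\leq\tau(1+4\xi)-\tau(-1+\xi)\leq(1+\tfrac49\xi)-(\tfrac12+\tfrac35\xi)\leq\tfrac12.\]
Thus $\delta^u\leq1/2\leq A$.

\smallskip
\noindent\textit{Step 5: full orbits.}
Put $G\equiv AY^s_\mu+BY^u_{\mu'}$. By (\ref{center}), a zero of $e_jp-G$ gives a point of $K$, so it is real. Lemma~\ref{LMM:zero} yields
\begin{equation}\label{full}
w_j\geq1-A\delta^s-B\delta^u.
\end{equation}
We also know $\delta^s\leq\min\{B,1/2\}$ and $\delta^u\leq\min\{A,1/2\}$. These facts are symmetric under time reversal. We may therefore drop the assumption $B\leq A$ and assume $B\delta^u\leq A\delta^s$ instead.

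Then $w_j\geq\omega\equiv1-2A\delta^s$. By (\ref{functional}), $q_\nu(Y^s_\nu)\geq u\equiv A(1-\delta^s)-B$ on $[-1,1]$. If $\delta^s\geq B/2$, then Lemma~\ref{LMM:cheb} (ii) for $[-\omega,\omega]$ and Lemma~\ref{LMM:numerical} give
\[\delta^s\leq\max_\nu(1-\psi_\nu(u))\leq\tau(1/\omega)-\tau(u/\omega)<\delta^s.\]
Hence $\delta^s<B/2$, and $w_j\geq\omega>1-AB$.
\end{proof}

\section{Dynamics and Parameter Space over $\R$}\label{SEC:real}

From now on $(\alpha,\beta)=(1,b)/(1+|b|)$ and $\omega\equiv1-AB\geq3/4$. Let $\mathcal{N}$ be the set of $(p,b)$ so that $p$ is normalized, its leading coefficient has the sign fixed for $\mathcal{P}$, and $w_j\geq\omega$ for all $j$. For fixed $b$, this is a closed subset of the $(d-1)$-dimensional affine space $\{\deg p\leq d,\ p(\pm1)=e_\pm\}$.

A unique affine change takes $(p,b)\in\mathcal{N}$ to the system of some $(P,b)\in\mathcal{P}\times\R^{\times}$. Conversely, the normalization is recovered from $(P,b)$ by solving (\ref{normal}). The argument of $\psi_\nu$ there is a convex combination of $M_\pm$, and $\psi'_\nu<1$ at a solution by (\ref{modulus}). So the solution is unique by concavity, and analytic in $(P,b)$ by the implicit function theorem.

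We thus regard $\mathcal{N}$ as a subset of $\mathcal{P}\times\R^{\times}$, with $(p,b)$ as analytic coordinates. By Theorem~\ref{THM:apriori} it is a neighborhood of $\mathcal{M}_{\R}$. Throughout this section $(p,b)\in\mathcal{N}$, and maximality is not assumed.

\subsection{Variation of the sides}

Put $u^s\equiv A(1-B/2)-B$ and $u^u\equiv B(1-A/2)-A$. By Lemma~\ref{LMM:cheb} (ii) and Lemma~\ref{LMM:numerical} with $\delta=B/2$, we have $u^s>-\omega$ and $\psi_\nu(u^s)>1-B/2$. So (\ref{trap}) holds with $r_\pm=1-B/2$, and likewise for the reversed system. All four sides exist, and on $[-1,1]$
\begin{equation}\label{range}
1-B/2<\psi_\nu(u^s)\leq Y^s_\nu\leq1,\qquad 1-A/2<\psi_\nu(u^u)\leq Y^u_\nu\leq1.
\end{equation}

For $x\geq1/2$ one has $T'(x)^2\geq24(T(x)+1)$, since this reduces to $9(2x+1)^2\geq24(x+1)$. Also $u^s+\omega=A(4A+B)/2$. Hence Lemma~\ref{LMM:cheb} (ii) gives
\[q_\nu'(\psi_\nu(u^s))^2\geq\frac{d^2}{9}\cdot24\,\omega(u^s+\omega)\geq d^2A(4A+B)\equiv(\Lambda^s)^2.\]
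The zeros of $q'_\nu$ are real and at most $c_\nu$. It follows that
\begin{equation}\label{expansion}
|q'_\nu(y)|\geq\Lambda^s\geq3\sqrt A\qquad\mbox{whenever }\Re y\geq\psi_\nu(u^s).
\end{equation}
Let $\theta^s$ be the smaller solution of $\theta=A/(\Lambda^s-B\theta)$. Since $(\Lambda^s)^2-4AB\geq4d^2A^2$,
\begin{equation}\label{theta}
\theta^s=\frac{2A}{\Lambda^s+\sqrt{(\Lambda^s)^2-4AB}}\leq\min\Bigl\{\frac1{2d},\ \frac23\sqrt A\Bigr\}.
\end{equation}
Define $\Lambda^u$ and $\theta^u$ by exchanging $A$ and $B$. Below, a dot denotes the derivative along a variation of $p$, not necessarily normalized, with $b$ fixed.

\begin{lmm}\label{LMM:variation}
For $|t|\leq1$ we have $A|(Y^s_\nu)'(t)|\leq B\theta^s$. For fixed $t\in[-1,1]$ there are numbers $0<\eta_n\leq(\theta^s)^n$ so that every variation satisfies
\[A\dot Y^s_\nu(t)=-\sum_{n\geq1}\eta_n\,e_{\nu_n}\dot p(x_n).\]
The symmetric statements hold for $Y^u_\nu$.
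\end{lmm}

\begin{proof}
Write the recurrence as $q_{\nu_n}(y_n)=Ay_{n+1}+\epsilon_nBy_{n-1}$ with $y_0=t$ and signs $\epsilon_n$. Put $a_n\equiv q'_{\nu_n}(y_n)$, so that $|a_n|\geq\Lambda^s$. The equations
\[\rho_n=A/(a_n-\epsilon_{n+1}B\rho_{n+1})\]
have a solution with $|\rho_n|\leq\theta^s$: solve backward from $\rho_N=0$ and take a subsequential limit. For real $t$ all $\rho_n$ are positive.

The products $\eta_n\equiv\rho_1\cdots\rho_n$, with $\eta_0\equiv1$, satisfy $a_n\eta_n=A\eta_{n-1}+\epsilon_{n+1}B\eta_{n+1}$. Differentiate the recurrence, letting both $p$ and $t$ vary. The $\dot y_n$ are bounded by Cauchy's estimate. Multiplying by $\eta_n$ and summing over $n\geq1$ leaves
\[A\dot y_1+\sum_{n\geq1}\eta_ne_{\nu_n}\dot p(x_n)=\epsilon_1B\eta_1\dot t.\qedhere\]
\end{proof}

The four sides enclose all bounded real orbits.

\begin{lmm}\label{LMM:enclose}
Every bounded real solution $(x_n)_{n\in\Z}$ of (\ref{rec}) satisfies $|x_n|\leq1$, $\nu x_{n+1}\leq Y^s_\nu(x_n)$ and $\nu x_{n-1}\leq Y^u_\nu(x_n)$ for all $n$ and $\nu$.
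\end{lmm}

\begin{proof}
The first claim follows from (\ref{modulus}). Let $m\equiv\sup_{n,\nu}(\nu x_{n+1}-Y^s_\nu(x_n))$. Suppose that $y=\nu x_{n+1}$ exceeds $Y=Y^s_\nu(x_n)$. Then
\[q_\nu(y)=A\nu^*x_{n+2}+e_\nu\beta x_n\leq AY^s_{\nu^*}(\nu y)+Am+e_\nu\beta x_n.\]
Subtract (\ref{functional}) and use (\ref{expansion}) and Lemma~\ref{LMM:variation}. This gives $(\Lambda^s-B\theta^s)(y-Y)\leq Am$, that is, $y-Y\leq\theta^sm$. Hence $m\leq0$. The last claim is symmetric.
\end{proof}

\subsection{Gap functions}

For a sign $e$ put
\[S_e\equiv AY^s_{e\sgn\alpha}+BY^u_{e\sgn\beta},\qquad h_e\equiv ep-S_e.\]
By (\ref{range}), $\omega<S_e\leq1$ on $[-1,1]$. By Lemma~\ref{LMM:variation} and (\ref{theta}), on the closed unit disk
\begin{equation}\label{slope}
|S'_e|\leq B\theta^s+A\theta^u<\min\{1,\Lambda^s,\Lambda^u\}.
\end{equation}
By (\ref{modulus}) and Rouch\'e's theorem, $h'_e$ has exactly $d-1$ zeros in the unit disk. The oscillation of $S_e$ on $[-1,1]$ is at most $1/4<w_i$, so $h_e$ has a local extremum in each $(z_i,z_{i+1})$. These account for all the zeros of $h'_e$, which are therefore simple.

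\begin{dfn}[\textbf{Gap Functions}]
For $1\leq j\leq d-1$, let $t_j$ be the point where $h_{e_j}$ attains its maximum on $[z_j,z_{j+1}]$, and put $\Delta_j\equiv h_{e_j}(t_j)$. The $j$-th \textit{special sequence} $(x_n)_{n\in\Z}$ has $x_0=t_j$, and is given by the stable side with $\nu_1=e_j\sgn\alpha$ for $n\geq1$ and by the unstable side with $\nu_{-1}=e_j\sgn\beta$ for $n\leq-1$.
\end{dfn}

The maximum is non-degenerate, so $t_j$ and $\Delta_j$ are real analytic. Moreover
\begin{equation}\label{gap}
w_j-1\leq\Delta_j<e_jp(t_j)-\omega\leq w_j-\omega.
\end{equation}
By (\ref{center}), the $j$-th special sequence is an orbit iff $\Delta_j=0$. By (\ref{slope}), $|p'(t_i)|<\min\{\Lambda^s,\Lambda^u\}$ for all $i$. Comparing with (\ref{expansion}), we see that every special sequence satisfies
\begin{equation}\label{outside}
x_n\in[-1,t_1)\cup(t_{d-1},1]\qquad(n\neq0),
\end{equation}
where the interval is the one on the side $\nu_n$.

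Write $\Delta\equiv(\Delta_1,\dots,\Delta_{d-1})$. Let $\mathcal{Z}\subset\mathcal{N}$ be the set where all $\Delta_j\geq0$, and let $\mathcal{Z}_b$ be its slice. By (\ref{gap}), $\mathcal{Z}$ lies in the interior of $\mathcal{N}$.

\begin{prp}\label{PRP:special}
{\rm(i)} We have $\mathcal{M}_{\R}\subset\mathcal{Z}$.

{\rm(ii)} Let $(p,b)\in\mathcal{Z}$. If a bounded real orbit has $x_0=t_j$, then $\Delta_j=0$ and the orbit is the $j$-th special sequence.
\end{prp}

\begin{proof}
(i) A zero of $h_{e_j}$ gives a point of $K$, so it is real for a maximal system. Apply Lemma~\ref{LMM:zero} with $G=S_{e_j}$.

(ii) By Lemma~\ref{LMM:enclose}, $e_jp(t_j)=e_j\alpha x_1+e_j\beta x_{-1}\leq S_{e_j}(t_j)$. Since $\Delta_j\geq0$, equality holds. So $x_1$ and $x_{-1}$ lie on the corresponding sides.
\end{proof}

\subsection{Transversality}

Since $t_j$ is a critical point of $h_{e_j}$, Lemma~\ref{LMM:variation} gives a Melnikov-type formula along the $j$-th special sequence:
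\begin{equation}\label{melnikov}
\dot\Delta_j=e_j\dot p(t_j)+\sum_{n\neq0}\eta_ne_{\nu_n}\dot p(x_n).
\end{equation}
Here $\eta_n>0$, and each of $\sum_{n\geq1}\eta_n$ and $\sum_{n\leq-1}\eta_n$ is at most $1/(2d-1)\leq1/5$.

\begin{thm}[\textbf{Transversality}]\label{THM:transversality}
At every point $(P,b)$ of $\mathcal{Z}$ the following hold.
\begin{enumerate}
\item The differential of $\Delta$ with $b$ fixed is invertible.
\item If $\Delta_j=0$, then $\frac{d}{ds}\Delta_j(P_s,b)|_{s=1}>0$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (i)]
Let $\dot p\neq0$ have degree at most $d$ and $\dot p(\pm1)=0$. Scale it so that $|\dot p(t_i)|\leq|p(t_i)|$ for $1\leq i\leq d-1$, with equality for some $i=j$. Let $l_0,\dots,l_d$ be the Lagrange polynomials of the nodes $-1,t_1,\dots,t_{d-1},1$. The values of $p$ at these nodes alternate in sign. So for $x\in[t_{d-1},1]$, each term of the Lagrange formula for $e_+p(x)$ is non-positive except $l_d(x)\leq1$. Therefore
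\[|\dot p(x)|\leq\sum_{i=1}^{d-1}|p(t_i)l_i(x)|\leq1-e_+p(x).\]
Similarly $|\dot p|\leq1-e_-p$ on $[-1,t_1]$.

By (\ref{range}) and (\ref{outside}), $|\dot p(x_n)|\leq1-u^s$ for $n\geq1$ and $|\dot p(x_n)|\leq1-u^u$ for $n\leq-1$. These two bounds add up to $2+AB$. Since $|p(t_j)|>\omega$ by (\ref{gap}), formula (\ref{melnikov}) gives
\[|\dot\Delta_j|\geq\tfrac34-\tfrac15\cdot\tfrac94>0.\qedhere\]
\end{proof}

\begin{proof}[Proof of (ii)]
The map $f_{P_s,b}$ is linearly conjugate to $f_{aP,b}$ with $a=s^{d-1}$. In the coordinate normalizing $P$, the latter has polynomial $\gamma+a(p-\gamma)$, where $\gamma\equiv(\alpha+\beta)\zeta$. Normalizing again multiplies $\Delta_j$ by a positive analytic factor. So it suffices to show that (\ref{melnikov}) is positive for $\dot p=p-\gamma$.

The polynomial $q_\nu+\omega$ has real zeros with mean $\nu\zeta$. The largest is $\psi_\nu(-\omega)$, and the smallest is at most $-\psi_{-\nu}(-\omega)$. By Lemma~\ref{LMM:cheb} (ii),
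\[\psi_\pm(-\omega)\geq1-\bigl(\tau(\tfrac43)-\tfrac12\bigr)\geq\tfrac12-\tfrac1{27}=\tfrac{25}{54}.\]
Since $y_n\geq\psi_{\nu_n}(-\omega)$, we get $d\nu_n\zeta\leq(d-1)y_n-\frac{25}{54}$. That is,
\[\tilde y_n\equiv\nu_n(x_n-\zeta)\geq\frac1d\Bigl(y_n+\frac{25}{54}\Bigr)>0\qquad(n\neq0).\]
As $\Delta_j=0$, the recurrence gives
\[e_j\dot p(t_j)=A\tilde y_1+B\tilde y_{-1}\geq\frac1d\Bigl(\frac34+\frac{25}{54}\Bigr)>\frac{6}{5d}.\]
For $n\geq1$ it gives $e_{\nu_n}\dot p(x_n)=A\tilde y_{n+1}+e_{\nu_n}\beta(x_{n-1}-\zeta)\geq-2B$. For $n\leq-1$ the corresponding bound is $-2A$. Hence $\dot\Delta_j>\frac6{5d}-\frac2{2d-1}\geq0$.
\end{proof}

\section{Synthesis: Proof of the Main Theorem}\label{SEC:synthesis}

Fix $b$. The map $\Delta:\mathcal{Z}_b\to[0,\infty)^{d-1}$ is a local homeomorphism by Theorem~\ref{THM:transversality} (i). It is proper, since $\mathcal{Z}_b$ is closed in the coordinate $p$ and (\ref{gap}) bounds $\max_{[-1,1]}|p|$ in terms of $\Delta$. Hence it is a covering, and \textit{each component of $\mathcal{Z}_b$ is mapped homeomorphically onto the orthant}.

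\subsection{Hyperbolic horseshoes}

Let $\mathcal{Z}_b^\circ$ be the part of $\mathcal{Z}_b$ where all $\Delta_j>0$. There $K_{\R}\equiv K\cap\R^2$ avoids the lines $\{x=t_j\}$ by Proposition~\ref{PRP:special} (ii). Recording the component of $\R\setminus\{t_1,\dots,t_{d-1}\}$ that contains $x_n$ defines a continuous \textit{itinerary map} $K_{\R}\to\{1,\dots,d\}^{\Z}$.

Call $p\in\mathcal{Z}_b^\circ$ \textit{standard} if $K_{\R}$ is hyperbolic and the itinerary map is a homeomorphism. Standard parameters belong to $\mathcal{H}_{\R}$, so their limits belong to $\mathcal{M}_{\R}$.

\begin{lmm}\label{LMM:split}
If $p\in\mathcal{Z}_b$ is a limit of standard parameters, then every orbit of tangencies is the $j$-th special sequence for some $j$ with $\Delta_j=0$.
\end{lmm}

\begin{proof}
Otherwise the orbit avoids the lines $\{x=t_j\}$, by Proposition~\ref{PRP:special} (ii). The two cycles to which it is asymptotic avoid them too, because special sequences are not periodic by (\ref{outside}). So the orbit stays at a positive distance from the lines.

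At the tangency, the complex invariant manifolds have an isolated intersection of multiplicity at least two. For a nearby standard parameter, all intersections of their continuations are real and transverse. So the tangency splits into at least two distinct points of $K_{\R}$. These lie on compact pieces of the invariant manifolds which vary continuously. Their orbits are therefore close to the orbit of tangencies, uniformly in $n\in\Z$. They have the same itinerary, a contradiction.
\end{proof}

We recall the classical construction of horseshoes (compare~\cite{DN}, \cite[Lemma 5.1]{FM} and~\cite{AA}). Let $I$ be a compact interval symmetric about $0$. Suppose that $p^{-1}(I)$ consists of $d$ disjoint subintervals of $I$ on which $|p'|\geq2$. For each sequence $(g_n)$ of inverse branches, the map $(x_n)\mapsto(g_n(\alpha x_{n+1}+\beta x_{n-1}))$ is a contraction of $I^{\Z}$. So the orbits in $I$ form a full shift. This set is hyperbolic by the usual cone condition, since $|p'|>A+B$.

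\begin{thm}[\textbf{Hyperbolic Horseshoes}]\label{THM:horseshoe}
Every $p\in\mathcal{Z}_b^\circ$ is standard.
\end{thm}

\begin{proof}
By (\ref{gap}), each component of $\mathcal{Z}_b^\circ$ contains parameters for which all $\Delta_j$, and hence $w\equiv\min w_j$, are arbitrarily large. The inverse branches of $p$ are holomorphic on $\{|u|<w\}$. They are bounded there by $1+2w^{1/d}$, because $|p(x)|\geq((|x|-1)/2)^d$ for $|x|\geq1$. By Cauchy's estimate, the construction above applies with $I=[-1,1]$ when $w$ is large. Since $|p(t_j)|>1$, the points $t_j$ separate the $d$ subintervals. Hence each component contains a standard parameter.

Suppose that $K_{\R}$ is hyperbolic at some $p\in\mathcal{Z}_b^\circ$. It is the maximal invariant set in a large square. So at nearby parameters $K_{\R}$ is hyperbolic and is conjugate to it by a homeomorphism close to the identity. This conjugacy preserves itineraries. Thus near $p$ either all parameters are standard or none is.

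In particular the standard parameters form an open set. At a limit of standard parameters in $\mathcal{Z}_b^\circ$, the system is maximal and has no tangency by Lemma~\ref{LMM:split}. It is hyperbolic by Theorem~\ref{THM:known}, hence standard. So the standard parameters also form a closed subset of $\mathcal{Z}_b^\circ$.
\end{proof}

\subsection{End of the proof}\label{SUB:end}

\begin{proof}[Proof of the Main Theorem]
Since $\mathcal{Z}_b^\circ$ is dense in $\mathcal{Z}_b$, Theorem~\ref{THM:horseshoe} and Proposition~\ref{PRP:special} (i) give $\mathcal{M}_{\R}=\mathcal{Z}$.

Suppose that $\Delta_j=0$ at a point of $\mathcal{Z}$. In the $(x_1,x_0)$-plane consider the curves
\[e_j\alpha x_1=AY^s_{e_j\sgn\alpha}(x_0)\qquad\mbox{and}\qquad e_j\alpha x_1=e_jp(x_0)-BY^u_{e_j\sgn\beta}(x_0).\]
The first is a stable side and the second is the image of an unstable side. They lie in invariant manifolds of saddles of period one or two. The difference of the right-hand sides is $h_{e_j}$, which has a non-degenerate maximum with value $\Delta_j$. So the $j$-th special sequence is an orbit of quadratic tangencies, unfolded by $\Delta_j$.

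Different $j$ give different orbits by (\ref{outside}), and there are no others by Lemma~\ref{LMM:split}. This proves (ii). By Theorem~\ref{THM:known} the non-wandering set is $K$, which is not hyperbolic when it contains a tangency. With Theorem~\ref{THM:horseshoe} this proves (i).

Next we prove (iii). Its last sentence follows from Theorem~\ref{THM:truncation} (iii). Let $P$ have $d$ simple real zeros and put $\Sigma\equiv\{s>0:(P_s,b)\in\mathcal{M}_{\R}\}$. This set is closed in $\R$, because $P_s\to\pm x^d$ as $s\to0$ and $(\pm x^d,b)\notin\mathcal{M}_{\R}$. It contains all large $s$, locally uniformly in $P$, by the classical construction applied to $s^{d-1}P$.

By Theorem~\ref{THM:transversality} (ii), the values of $s$ immediately to the right of any point of $\Sigma$ give horseshoes. Hence $\Sigma=[\stgc,\infty)$ for some $\stgc>0$. If some $\Delta_j$ vanishes at a point of $\Sigma$, the same theorem shows that values immediately to its left are not in $\Sigma$. So this happens only at $\stgc$. It does happen there, since otherwise $\stgc$ would be interior to $\Sigma$. By the implicit function theorem, each equation $\Delta_j(P_s,b)=0$ that holds at $\stgc$ defines $s$ locally as an analytic function of $(P,b)$. Nearby, $\stgc$ is the maximum of these functions. This proves (iii).

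Finally, the polynomials in $\mathcal{P}$ with $d$ simple real zeros form a path-connected set. Join two points of $\mathcal{Z}_b$ by a path in this set and apply $P\mapsto P_s$ with $s$ large. The new path lies in $\mathcal{Z}_b$, and by (iii) its endpoints are joined to the given points within $\mathcal{Z}_b$. So $\mathcal{Z}_b$ is non-empty and connected, and $\Delta$ maps it bijectively onto the orthant. By Theorem~\ref{THM:transversality} (i), $(\Delta,b)$ is a real analytic diffeomorphism.
\end{proof}

The Main Corollary follows at once for $d\geq3$, and from the Main Theorem of~\cite{AI} for $d=2$.

At the vertex $\Delta=0$, (\ref{gap}) gives $1-|b|/(1+|b|)^2<w_j\leq1$. Any limit of $p$ as $b\to0$ therefore equioscillates at $d+1$ points of $[-1,1]$ and equals $\pm T_d$. Hence $P\to\pm2T_d(x/2)$.

\section{Proofs of the Lemmas in One Variable}\label{SEC:lemmas}

We drop the subscript $\nu$.

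\begin{proof}[Proof of Lemma~\ref{LMM:branch}]
Fix $u_0>q(c)$ and $0<\phi<\pi$, and let $z(r)\equiv\psi(u_0+re^{i\phi})$. For $z\in\HH$ put $\vartheta(z)\equiv\sum\arg(z-c')$, summed over the critical points $c'$. The curve $z(r)$ moves in the direction $\phi-\vartheta(z)$. For small $r>0$ it lies in
\[\{\Re z>c,\ \Im z>0,\ \vartheta(z)<\phi\}.\]
In this region $\Im z$ increases along the curve. At a boundary point with $\vartheta=\phi$ the curve moves horizontally to the right, which decreases $\vartheta$. At a boundary point with $\Re z=c$ we have $\pi/2\leq\vartheta\leq\phi$, so $\Re z$ increases. Hence the curve never leaves the region, and $\psi(\HH)\subset\HH\cap\{\Re z>c\}$.

By symmetry, $\psi$ maps $(\C\setminus\R)\cup(u,v)$ into $(\C\setminus\R)\cup(\psi(u),\psi(v))$. In such a domain, the disk on the real interval consists of the points within a universal hyperbolic distance of that interval. The second claim follows from the Schwarz lemma. This last argument is Sullivan's; see~\cite[Chapter VI]{MS}.
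\end{proof}

\begin{proof}[Proof of Lemma~\ref{LMM:cheb}]
(i) For $d=3$, affine changes in the source and target turn $p$ into $T$, for which the claim is clear. Let $d\geq4$ and $w\in W(p)$, and let $x_1\leq\dots\leq x_d$ be the zeros of $p-w$. Either $c_+=x_d$ or
\[\frac1{x_d-c_+}=\sum_{i<d}\frac1{c_+-x_i}\geq\frac{d-1}{c_+-x_1}.\]
In both cases $x_d-c_+\leq(x_d-x_1)/d$. The same bound holds at the left end. So $x_d-x_1\leq dL/(d-2)$, and both distances are at most $L/(d-2)\leq L/2$.

(ii) After affine changes we may assume that $e_\nu V=[-1,1]$ and $q^{-1}([-1,1])\subset[-1,1]$. Then $q$ takes alternately values $\geq1$ and $\leq-1$ at $d+1$ points of $[-1,1]$. Write its leading coefficient as $2^{d-1}k^d$ with $k>0$. We have $k\geq1$, since otherwise $q-k^dT_d$ would have degree less than $d$ and $d$ sign changes.

On $\HH$ the polynomial $q$ omits $[-1,1]$. So $q=\cosh(d\Theta)$, where $\Theta$ is holomorphic, $\Re\Theta>0$ and $\Theta(y)=\log(2ky)+O(1/y)$. (This is the classical comb map.) Along $\R$, the function $\Im\Theta$ changes by $\pm\pi/d$ across each of the $d$ intervals mapped onto $[-1,1]$, and is otherwise constant. It goes from $\pi$ to $0$. Hence $0\leq\Im\Theta\leq\pi$ on $\R$, and therefore on $\HH$.

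Thus $\chi\equiv\cosh\Theta$ has $\Im\chi\geq0$, and $\chi(y)-ky$ tends to a real constant at infinity. By the maximum principle $\Im\chi(y)\geq k\Im y$. Let $\tau_d$ be the inverse of the last branch of $T_d$. On $(\psi(-1),\infty)$ the function $\chi=\tau_d\circ q$ is real analytic, so $\chi'\geq k\geq1$ there. This means $\psi'\leq\tau_d'$. Finally, for $0<\phi<\pi$,
\[\tau_d'(\cos\phi)=\frac{\sin(\phi/d)}{d\sin\phi}\leq\frac{\sin(\phi/3)}{d\sin\phi}=\frac3d\,\tau'(\cos\phi).\]
The same computation with hyperbolic functions covers arguments larger than $1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LMM:zero}]
Suppose that $e_jp<\Re G$ on $[z_j,z_{j+1}]$. Then $m\equiv\max|G|>w_j$. Let
\[\Omega\equiv\Bigl\{t\in\HH:\ |t|<M,\ \Bigl|\sum_i\arg(t-z_i)-(d-j)\pi\Bigr|<\frac\pi2\Bigr\}.\]
Each point of $\partial\Omega$ satisfies $|t|=M$, or $\Re p(t)=0$, or $t\in[z_j,z_{j+1}]$. In each case $e_jp-(1-r)G-rm\neq0$ there for $0\leq r\leq1$. So $e_jp-G$ and $e_jp-m$ have the same number of zeros in $\Omega$.

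The interval $[w_j,m]$ lifts under $e_jp$ to an arc that starts at the critical point in $(z_j,z_{j+1})$ and enters $\Omega$. The arc cannot meet $\partial\Omega$ again, since $e_jp$ takes no value in $(w_j,m]$ there. So $e_jp-m$ has a zero in $\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LMM:numerical}]
We have $u+\omega=A(2-3\delta)>0$ and $\omega\geq1-2AB\geq1/2$. Write $\tau(1/\omega)=1+\varepsilon$. Then $0<\varepsilon\leq1/9$ and $1-\omega=\omega\varepsilon(3+2\varepsilon)^2$. We must show $\omega T(1+\varepsilon-\delta)<u$, that is,
\[\omega\bigl(T(1+\varepsilon)-T(1+\varepsilon-\delta)\bigr)>2B+A\delta.\]
The left-hand side equals $\omega\delta\bigl((3-2\delta)^2+\varepsilon(24-12\delta)+12\varepsilon^2\bigr)$. Moreover
\[\omega\bigl(\varepsilon(24-12\delta)+12\varepsilon^2\bigr)\geq6\omega\varepsilon(3+2\varepsilon)\geq\tfrac32(1-\omega)=3A\delta.\]
So it suffices to prove
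\[\Psi\equiv(1-2A\delta)(3-2\delta)^2+3A\delta-2B/\delta-A>0.\]
For fixed $\delta$ and $A=1-B$, this is an affine function of $B\in[\delta,2\delta]$. At $B=\delta$ we have $2A\delta\leq1/2$, and with $v\equiv3-2\delta\geq2$ we get $\Psi\geq\frac12(v^2-v)-\frac34>0$. At $B=2\delta$ we get
\[\Psi=(1-AB)(2+A)^2+\tfrac32AB-4-A=A\bigl(\tfrac12B+3A^2+A^3\bigr),\]
which is positive unless $A=0$. Since $A>0$ in the statement, the lemma follows.
\end{proof}

\end{document}
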